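\documentclass[a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\cond}[1]{\par\smallskip\noindent{\bf #1.}\ }
\newcommand{\hf}{\tfrac12}
\newcommand{\dr}{{\rm dr}}
\newcommand{\ab}{{\bar\alpha}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[The six-vertex model in arbitrary electric fields]
{The free energy of the six-vertex model in arbitrary electric fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the formula of Sutherland, Yang and Yang for the free energy of the six-vertex model, for all positive weights and all horizontal and vertical electric fields. The usual derivation assumes that the Bethe roots condense on a curve in the complex plane. We avoid this assumption by inserting the columns of the model, at low density, into an auxiliary lattice whose Bethe roots are real. The free energy of the mixture is then computed once by rows and once by columns. As a consequence we obtain the surface tension at every slope, and show that it is strictly convex for all $\Delta<1$.
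\end{abstract}

\maketitle

\section{Introduction}

The free energy in an electric field is the basic thermodynamic quantity of the six-vertex model \cite{bax,lw}. To define it, let each edge $e$ of a toroidal square lattice with $L$ columns and $M$ rows carry an occupation number $n_e\in\{0,1\}$, subject to the ice rule $n_{\rm left}+n_{\rm bottom}=n_{\rm right}+n_{\rm top}$. A vertex has weight $a$ if its four edges agree, $b$ if a single path goes straight through it, and $c$ if a single path turns there. Set
\begin{align}
Z_{L,M}&=\sum\ \prod_{\rm vertices}({\rm weight})\prod_{e\ {\rm horizontal}}e^{H(n_e-\frac12)}\prod_{e\ {\rm vertical}}e^{V(n_e-\frac12)},
\\
f(H,V)&=\lim_{L\to\infty}\lim_{M\to\infty}\frac{\log Z_{L,M}}{LM},
\qquad
\Delta=\frac{a^2+b^2-c^2}{2ab}.
\end{align}
Every homogeneous six-vertex model with positive weights on the torus is of this form. One needs $f$ in both variables for two purposes: 1. Its singularities form the phase diagram of the model; 2. Its Legendre transform
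\begin{align}
\sigma(s,t)=\sup_{H,V}\Big(V(s-\hf)+H(t-\hf)-f(H,V)\Big)
\label{sigma}
\end{align}
is the surface tension at densities $s,t$ of occupied vertical and horizontal edges. This is the input to the variational description of lattices with fixed boundaries \cite{pr}, such as those representing the domain wall partition function and the scalar product of Bethe vectors \cite{kor,whe}.

Soon after E~H~Lieb's solution of square ice \cite{lie}, a formula for $f(H,V)$ was announced by B~Sutherland, C~N~Yang and C~P~Yang \cite{syy}. It was developed in \cite{lw,nol,bs,nk}, and it underlies the theory of limit shapes in \cite{pr,rs}. Its derivation assumes that the Bethe roots of the dominant eigenvector condense on a complex curve, which is itself unknown.

When one field vanishes and $\Delta<1$ the roots are real. In this case the formula is a theorem, through work that begins with \cite{yy} and includes \cite{koz,dghmt,dkkmt}. With both fields present, rigorous results are available at $\Delta=0$ \cite{ckp}, in the five-vertex limit \cite{dkw}, and for the stochastic states at $\Delta>1$ \cite{gs,agg}. Strict convexity of $\sigma$ follows from monotonicity arguments when $c\geq\max(a,b)$ \cite{she,lt}. Limit shapes with domain wall boundaries are the subject of the recent papers \cite{buf,bo}. To our knowledge, the formula of \cite{syy} has not been proved in general.

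We prove it here for all $a,b,c>0$ and all $H,V\in\RR$ (theorem \ref{main}). The answer is governed by two functions $m(q,\alpha)$ and $h(q,\alpha)$, which depend on the weights only through $\Delta$ and come from a linear integral equation on $[-q,q]$. If $v$ is the rapidity which fixes $a/b$, then
\begin{align}
(s,t)=\big(\hf-m(q,\alpha),\ \hf+m(q,v-\alpha)\big)
\quad\Longrightarrow\quad
\nabla\sigma(s,t)=\big(-h(q,v-\alpha),\ h(q,\alpha)\big).
\label{param}
\end{align}
For $\Delta<1$ we deduce that $\sigma$ is strictly convex, and analytic away from $(\hf,\hf)$. For $\Delta\geq1$ it is analytic, with positive definite Hessian, outside the coexistence region predicted in \cite{bs} (theorem \ref{tension}). These formulae are those of the physics literature; our contribution is their proof.

The starting point is a device from M~Wheeler's proof \cite{whe} of the Slavnov formula \cite{sla}: an inhomogeneous lattice built from rows can also be read as a product of commuting columns. We take an auxiliary lattice with real Bethe roots and replace a small fraction $\eta$ of its columns by columns of the model to be solved. Read by rows, this is a small perturbation of the Bethe equations, and the norm formula implied by Slavnov's determinant lets us follow the dominant eigenvector. Read by columns, the term of order $\eta$ contains the dominant eigenvalue of the inserted column, in a field which need not be small. Thus we never locate the complex roots of the homogeneous model, and we make no claim about their condensation. The exchange of rows and columns is also the basis of the quantum transfer matrix method \cite{suz,klu}. Our continuation in $\Delta$ follows the strategy of \cite{yy,dghmt,dkkmt}.

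In \S\ref{s-model} we recall the Bethe Ansatz and establish general properties of the thermodynamic limit. In \S\ref{s-int} we study the integral equations. The auxiliary lattice is solved in \S\ref{s-aux}, and the two theorems are stated and proved in \S\ref{s-free}.

\section{Six-vertex model in electric fields}
\label{s-model}

\subsection{Parametrization of the weights}

Write $\Delta=\epsilon\cos\omega$, with $\epsilon=\pm1$ and $\omega\in[0,\frac\pi2]\cup i\RR_{>0}$. Put $[z]=\sin(\omega z)/\omega$, which is entire in $\omega^2$, and
\begin{align}
a(z)=[1+\epsilon z],\qquad b(z)=[z],\qquad c=[1],\qquad r(z)=a(z)/b(z).
\label{weights}
\end{align}
We shall need the three constants
\begin{align}
\ell=\begin{cases}1,&\Delta\leq0,\\ \pi/\omega-1,&0<\Delta<1,\\ \infty,&\Delta\geq1,\end{cases}
\qquad
q_*=\begin{cases}\infty,&|\Delta|\leq1,\\ \pi/(2|\omega|),&|\Delta|>1,\end{cases}
\qquad
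H_0=\begin{cases}0,&\Delta\leq1,\\ |\omega|,&\Delta>1.\end{cases}
\end{align}
For $0<z<\ell$ the weights (\ref{weights}) are positive, have anisotropy $\Delta$, and satisfy $r'=-c/b^2<0$. If $\ell<\infty$ then $r(\ell-z)=1/r(z)$. In all cases $\log r$ decreases from $\infty$ to $H_0$ on $(0,\ell/2)$. After a common rescaling, any positive weights with $a\geq b$ are therefore
\begin{align}
(a,b,c)=\big(a(v),b(v),[1]\big),\qquad 0<v\leq\ell/2,\quad v<\infty.
\label{target}
\end{align}
The case $a<b$ reduces to this one by lemma \ref{l-sym} below.

\subsection{Transfer matrix and Bethe eigenvectors}

Let the $k^{\rm th}$ vertex of a row have weights $(a_k,b_k,c)$. The entries $A,B,C,D$ of the monodromy matrix are the partition functions of the row, without fields, with its two end edges fixed. Both ends are empty in $A$ and occupied in $D$, while $B$ creates a path. We write $|0\rangle$ for the empty state. By the ice rule, the row transfer matrix with field $H$ is conjugate to
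\begin{align}
T=e^{-HL/2}A+e^{HL/2}D
\end{align}
by a positive diagonal matrix independent of the weights. It preserves the number $n$ of paths. For positive weights each block is primitive, since its diagonal is positive and a single path can be moved by one site. Let $\Lambda_{L,n}$ be the Perron-Frobenius eigenvalue of the block.

Given a row rapidity $u$, we use two kinds of column with parameter $\beta$:
\begin{align}
\text{\it direct:}\quad(a_k,b_k)=\big(a(\beta+u),b(\beta+u)\big),
\qquad
\text{\it reflected:}\quad(a_k,b_k)=\big(b(\beta-u),a(\beta-u)\big).
\label{columns}
\end{align}
The following facts are classical \cite{bax,kor,kbi}.

\begin{lemma}
\label{l-aba}
\cond1 Homogeneous transfer matrices with the same $\Delta$ and $H$ commute.
\cond2 For columns of the form (\ref{columns}), suppose that $b(\lambda_j-\lambda_l)\neq0$ for $j\neq l$, and
\begin{align}
e^{-HL}\prod_{k=1}^{L}\frac{a_k(\lambda_j)}{b_k(\lambda_j)}=(-1)^{n-1}\prod_{l=1}^{n}\frac{a(\lambda_j-\lambda_l)}{a(\lambda_l-\lambda_j)},\qquad 1\leq j\leq n,
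\label{bethe}
\end{align}
with all factors finite and non-zero. Then $|\Psi\rangle=\prod_jB(\lambda_j)|0\rangle$ satisfies $T(u)|\Psi\rangle=\Lambda(u)|\Psi\rangle$, where
\begin{align}
\Lambda(u)=e^{-HL/2}\prod_ka_k(u)\prod_jr(\lambda_j-u)+e^{HL/2}\prod_kb_k(u)\prod_jr(u-\lambda_j).
\label{eig}
\end{align}
\cond3 Under the same assumptions, the scalar product $\langle0|\prod_jC(\lambda_j)|\Psi\rangle$ is a non-zero multiple of the Jacobian determinant of the logarithmic form of (\ref{bethe}).
\end{lemma}

Part {\bf 3} is the Gaudin-Korepin formula, the diagonal case of the Slavnov formula. To compare conventions, (\ref{weights}) is proportional to the $R$-matrix of \cite{whe} with rapidity $i\omega z$ and crossing parameter $i\omega$ or $i(\pi-\omega)$, and $\omega=0$ is the rational limit. A reflected column has $(a_k,b_k)=-\epsilon\,(a,b)(u-\beta-\epsilon)$. It differs from a direct one at most by a sign and conjugation by a Pauli matrix, so it obeys the same intertwining equation.

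\subsection{Conditions on the thermodynamic limit $G(s,H)$}

Let the columns carry positive weights with period $Q$, and let $L$ run over multiples of $Q$. Define $g_L(n/L,H)=L^{-1}\log\Lambda_{L,n}$ and interpolate linearly in the first argument.

\begin{lemma}
\label{l-limit}
\cond1 The function $g_L(s,H)$ is convex in $H$, and $g_L(1-s,-H)=g_L(s,H)$. It changes by $O(\delta)$ if $H$ changes by $\delta$, or if the logarithms of the weights change by $\delta$ in mean absolute value.
\cond2 Every sequence of sizes has a subsequence along which $g_L$ converges to a continuous function, locally uniformly in $s\in[0,1]$, $H$ and the weights.

\smallskip\noindent
Fix such a subsequence for homogeneous lattices, and call the limit $G(s,H)=G_{a,b,c}(s,H)$.
\cond3 Both iterated limits of $(LM)^{-1}\log Z_{L,M}$ exist and have the same value $F$. If all columns have the same $\Delta$, then
\begin{align}
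F=\lim_{L\to\infty}\max_{s}\Big(g_L(s,H)+V(s-\hf)\Big)
=\max_t\Big(\frac1Q\sum_{k=1}^{Q}G_{a_k,b_k,c}(t,V)+H(t-\hf)\Big).
\label{exchange}
\end{align}
\end{lemma}

\begin{proof}
\cond1 Let $Y_n$ be the partition function of a cylinder with $M$ rows, $n$ paths and free ends, so that $M^{-1}\log Y_n\to\log\Lambda_{L,n}$. The claims hold for $(LM)^{-1}\log Y_n$, the symmetry being $n_e\mapsto1-n_e$.

\cond2 Decompose a configuration counted by $Y_{n+1}$ into edge-disjoint paths. One of those joining bottom to top has at most $k=2LM/(n+1)$ steps. Erasing it changes the weight by a factor at most $C^k$, and there are at most $L2^{k+1}$ possibilities for the erased path. Letting $M\to\infty$, and then using the symmetry in {\bf 1}, we obtain
\begin{align}
-\frac{C}{L-n}\leq g_L\Big(\frac{n+1}L,H\Big)-g_L\Big(\frac nL,H\Big)\leq\frac{C}{n+1}.
\label{lip}
\end{align}
This gives equicontinuity away from $s=0,1$, and $g_L(s,H)\geq g_L(0,H)-O(s)$ near $s=0$. For the opposite bound, note that at most $2n$ vertices of a row touch an occupied vertical edge. The others form at most $2n+1$ runs, along which the horizontal edges are all empty or all occupied. Hence the row sums of the transfer matrix are at most $\binom LnC^{n+1}\Lambda_{L,0}$. This gives asymptotic equicontinuity at $s=0$, and by symmetry at $s=1$. Now apply the Arzel\`a-Ascoli theorem.

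\cond3 Let $\mathsf R$ be the row transfer matrix and $\mathsf C$ the product of $Q$ column transfer matrices, both including the two fields. Write their spectral radii as $e^{Lx_L}$ and $e^{QMy_M}$. Then
\begin{align*}
Z_{L,M}=\tr\mathsf R^M=\tr\mathsf C^{L/Q}\leq2^Me^{LMy_M}.
\end{align*}
Letting $M\to\infty$ and using primitivity gives $x_L\leq\liminf y_M+L^{-1}\log2$. In the same way $y_M\leq\liminf x_L+M^{-1}\log2$. So both sequences converge, to the same limit.

By reflection in the diagonal, a column is a homogeneous row with field $V$. If the columns have the same $\Delta$ they commute, and share their Perron-Frobenius vector in each sector. The dominant eigenvalues therefore multiply, which proves (\ref{exchange}).
\end{proof}

\begin{lemma}
\label{l-sym}
\cond1 We have $G_{b,a,c}(s,H)=G_{a,b,c}(s,-H)$. The function $f(H,V)=\max_s\big(G(s,H)+V(s-\hf)\big)$ is convex, and $f(H,V)=f(V,H)=f(-H,-V)$.
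\cond2 If $\Delta\geq1$, $a>b$ and $|H|\leq H_0$, then $G(s,H)=\log a+H(s-\hf)$.
\end{lemma}

\begin{proof}
\cond1 For the first identity, reflect a row from left to right and complement its horizontal edges. The rest follows from lemma \ref{l-limit}.

\cond2 Shifting a block of $n$ adjacent paths by one site in every row gives $\Lambda_{L,n}\geq c^2a^{L-2}e^{H(n-L/2)}$ for $0<n<L$. For the upper bound take $H=-V=\pm H_0$ and absorb the fields into the vertices. The weights become $a,a,be^{H},be^{-H},c,c$, with $be^{\pm H}<a$ and $c^2=(a-be^H)(a-be^{-H})$. The two kinds of corner occur equally often in a periodic row, so their weights may be replaced by $a-be^{\pm H}$. The weights are then $a$ times transition probabilities, as in \cite{gs}, whence $\Lambda_{L,n}e^{-H(n-L/2)}\leq2a^L$. Convexity extends the resulting bound on $G$ to $|H|\leq H_0$.
\end{proof}

\section{Integral equations for $m(q,\alpha)$ and $h(q,\alpha)$}
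\label{s-int}

\subsection{Definition of $m(q,\alpha)$ and $h(q,\alpha)$}

For $0<\alpha<\ell$ and real $x$, define continuous real functions by
\begin{align}
\log r(\alpha+ix)=e_\alpha(x)-i\phi_\alpha(x),
\qquad
\frac{[1+ix]}{[1-ix]}=e^{i\theta(x)},
\qquad
\phi_\alpha(0)=\theta(0)=0.
\end{align}
Here $e_\alpha$ is even, while $\phi_\alpha$ and $\theta$ are odd. With a prime for $\partial_x$, the Cauchy-Riemann equations read $\partial_\alpha e_\alpha=-\phi'_\alpha$ and $\partial_\alpha\phi_\alpha=e'_\alpha$. Putting $X=|[ix]|^2$ and $P_\alpha(x)=\frac{1}{2\pi}[2\alpha]/([\alpha]^2+X)$, we have
\begin{align}
K:=\frac{\theta'}{2\pi}=P_1,
\qquad
\phi'_\alpha=\pi(P_\alpha-\epsilon P_{1+\epsilon\alpha}),
\qquad
e_\alpha=\hf\log\frac{a(\alpha)^2+X}{b(\alpha)^2+X}.
\label{explicit}
\end{align}
These are functions on $\TT$, where $\TT=\RR$ if $q_*=\infty$ and $\TT=\RR/2q_*\mathbb Z$ otherwise. We write $*$ for convolution on $\TT$. The function $X$ increases on $(0,q_*)$. The kernel $K$ has mass at most $1$, and it is positive unless $\Delta=0$, when it vanishes.

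Fix $0<q<q_*$. Let $I=[-q,q]$, $I^c=\TT\setminus I$, $K_I\psi=K*(1_I\psi)$ and $\langle\psi_1,\psi_2\rangle=\int_I\psi_1\psi_2$. The operator $K_I$ is symmetric for this pairing, and its norm on $C(I)$ is less than $1$. Hence
\begin{align}
\psi^\dr=\psi+\epsilon K_I\psi^\dr
\label{dress}
\end{align}
has a unique solution on $I$, which the same equation extends to $\TT$. Define
\begin{align}
\xi&=1^\dr,&
2\pi\rho_\alpha&=(\phi'_\alpha+ie'_\alpha)^\dr,&
S_\alpha&=\langle1,\rho_\alpha\rangle,&
m_\alpha&=\hf-S_\alpha,
\label{def1}\\
h_\alpha&=e_\alpha^\dr(q)/\xi(q),&
E_\alpha&=(e_\alpha-h_\alpha)^\dr,&
2\pi W(\alpha,\beta)&=\langle E_\alpha,\phi'_\beta\rangle,&
\kappa&=\pi/\xi(q)^2.
\label{def2}
\end{align}
We show in lemma \ref{l-pos} that $\xi>0$. All these quantities are analytic in $q,\alpha,\beta$, and we write $m(q,\alpha)$ and $h(q,\alpha)$ when $q$ has to be displayed. Since $E_\alpha(\pm q)=0$, integration by parts gives $E'_\alpha=(e'_\alpha)^\dr=2\pi\im\rho_\alpha$ and
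\begin{align}
\int_I\rho_\alpha(x)\log r(\beta\pm ix)\,dx=W(\beta,\alpha)+h_\beta S_\alpha\mp W(\alpha,\beta).
\label{pair}
\end{align}

\subsection{Positivity and behaviour as $q\to q_*$}

Let $\Pi_\alpha=P_\alpha$ if $\ell=\infty$. If $\ell<\infty$, let
\begin{align}
\Pi_\alpha(x)=\frac1\ell\,\frac{\sin(\pi\alpha/\ell)\cosh(\pi x/\ell)}{\sinh^2(\pi x/\ell)+\sin^2(\pi\alpha/\ell)},
\label{Pi}
\end{align}
summed over translates when $\TT$ is a circle. Its Fourier transform is $\cosh((\frac\ell2-\alpha)k)/\cosh(\frac\ell2k)$. That of $P_\alpha$ is $\sinh((\nu-\alpha)k)/\sinh(\nu k)$ with $\nu=\pi/(2\omega)$ if $\omega>0$, and $e^{-\alpha|k|}$ otherwise. Comparing transforms gives
\begin{align}
\phi'_\alpha=\pi(\Pi_\alpha-\epsilon K*\Pi_\alpha),\qquad\int_\TT\Pi_\alpha=1.
\label{fourier}
\end{align}
For $\epsilon=-1$ we also use the resolvent $R$, defined by $R+K*R=K$. Its transform is
\begin{align*}
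\frac{\sinh((\nu-1)k)}{2\sinh((\nu-\frac12)k)\cosh(k/2)}\quad(\omega>0),
\qquad
\frac{e^{-|k|/2}}{2\cosh(k/2)}\quad(\omega^2\leq0).
\end{align*}
For $0\leq y<z$, the functions $\cosh(yk)/\cosh(zk)$, $\sinh(yk)/\sinh(zk)$ and $e^{-z|k|}$ are Laplace transforms in $k^2$ of positive measures, namely laws of Brownian exit times. So $\Pi_\alpha$ and $R$ are mixtures of heat kernels on $\TT$. In particular $\Pi_\alpha>0$ and $\Pi'_\alpha<0$ on $(0,q_*)$, while $R\geq0$ is non-increasing there and has mass at most $\hf$.

\begin{lemma}
\label{l-pos}
\cond1 We have $\xi>0$ on $\TT$ and $\re\rho_\alpha>0$ on $I$. If $\alpha<\ell/2$, then $E'_\alpha<0$ on $(0,q_*)$.
\cond2 We have $2m_\alpha=\int_{I^c}\Pi_\alpha\,\xi$.
\cond3 If $\Delta\leq1$, then $m_\alpha\to0$ as $q\to q_*$.
\cond4 If $\Delta>1$, then $2m_\alpha\downarrow\tanh(H_0\alpha)$ and $h_\alpha\to H_0$ as $q\uparrow q_*$, and $2W(\alpha,\beta)+h_\alpha\geq\log r(\alpha+\beta)$.
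\end{lemma}

\begin{proof}
\cond1 For $x,y\in(0,q_*)$, the point $x+y$ is further from $0$ in $\TT$ than $x-y$. Hence convolution with $K$ or $R$ preserves the sign on $(0,q_*)$ of an odd function.

Let $\epsilon=1$. The claims on $\xi$ and $E'_\alpha$ follow from the Neumann series, since $e'_\alpha<0$ on $(0,q_*)$ by (\ref{explicit}). By (\ref{fourier}), on $I$ we have
\begin{align*}
(1-K_I)\big(2\re\rho_\alpha-\Pi_\alpha+\Pi_\alpha(q)\big)=\Pi_\alpha(q)(1-K_I1)-K*(1_{I^c}\Pi_\alpha)>0.
\end{align*}
Therefore
\begin{align}
2\re\rho_\alpha>\Pi_\alpha-\Pi_\alpha(q)\geq0\quad{\rm on}\ I.
\label{lower}
\end{align}

Let $\epsilon=-1$. On $I$ we have $\xi=(1-K_I^2)^{-1}(1-K_I1)>0$, and then (\ref{dress}) gives $0<\xi\leq1$ on $\TT$. Equation (\ref{dress}) can be rewritten as
\begin{align*}
\psi^\dr=(\psi-R*\psi)+R*(1_{I^c}\psi^\dr).
\end{align*}
For $\psi=\phi'_\alpha$ the first term is $\pi\Pi_\alpha>0$. For $\psi=e'_\alpha$ it is $\pi\int_\alpha^{1/2}\Pi'_y\,dy$, because $e_\alpha=\int_\alpha^{1/2}\phi'_y\,dy$, and this is negative on $(0,q_*)$. Iteration proves both claims.

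\cond2 By (\ref{dress}), $(1-\epsilon K*)(1_I\psi^\dr)=\psi-1_{I^c}\psi^\dr$ on $\TT$. Integrating against $\Pi_\alpha$ gives
\begin{align}
\frac1\pi\langle\phi'_\alpha,\psi^\dr\rangle=\int_\TT\Pi_\alpha\,(\psi-1_{I^c}\psi^\dr).
\label{out}
\end{align}
Now take $\psi=1$.

\cond3 For $\epsilon=-1$ use {\bf 2} and $\xi\leq1$. For $\epsilon=1$ integrate (\ref{lower}), and use $m_\alpha>0$.

\cond4 Here $K$ has mass $1$, so the identity preceding (\ref{out}) gives $\int_{I^c}\psi^\dr=\int_\TT\psi$. With $\psi=1$, part {\bf 2} shows that $2m_\alpha$ lies between $2q_*P_\alpha(q_*)=\tanh(H_0\alpha)$ and $2q_*P_\alpha(q)$. Monotonicity in $q$ is part of lemma \ref{l-diff}, whose proof does not use the present statement.

The function $e_\alpha(x)$ is harmonic in $(\alpha,x)$ and tends to $H_0$ as $\alpha\to\infty$. Its mean over $\TT$ is thus $H_0$, and $\int_\TT P_\beta e_\alpha=\log r(\alpha+\beta)$. Taking $\psi=e_\alpha-h_\alpha$ we get $2q_*(H_0-h_\alpha)=\int_{I^c}E_\alpha$. On odd functions $K_I$ has norm at most $1-2q_*\min K$, so $E'_\alpha$ stays bounded as $q\to q_*$, and the integral tends to zero. Finally $E_\alpha\leq0$ on $I^c$ by {\bf 1}, so (\ref{out}) gives the last inequality.
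\end{proof}

\subsection{Differential identities}

From now on a negative argument $\alpha$ of $e,\phi,\rho,S,E$ or $W$ stands for $|\alpha|$, and $\ab=v-\alpha$. The functions $m$ and $h$ are extended to all $\alpha$ by the next lemma.

\begin{lemma}
\label{l-diff}
\cond1 The functions $m$ and $h$ extend analytically to $(0,q_*)\times\RR$. As functions of $\alpha$, $m$ is odd and $h$ is even. If $\ell<\infty$, both change sign under $\alpha\mapsto\alpha+\ell$. Moreover
\begin{align}
dh_\alpha+i\kappa\,dm_\alpha=-\zeta(q,\alpha)\,(dq-i\,d\alpha),
\label{CR}
\end{align}
where $\zeta(q,-\alpha)=\overline{\zeta(q,\alpha)}$, $\im\zeta>0$ for $0<\alpha<\ell$, and $\re\zeta>0$ for $|\alpha|<\ell/2$.
\cond2 For $0<|\alpha|,|\ab|<\ell$ put $w=b(v)$ if $\alpha\ab>0$ and $w=a(v)$ otherwise, and define
\begin{align}
\cF&=\log w+\sgn(\ab)\big(\hf h_\alpha+W(\alpha,\ab)\big)+\sgn(\alpha)\big(\hf h_\ab+W(\ab,\alpha)\big),
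\qquad
\cG=\cF-m_\alpha h_\ab.
\label{FG}
\end{align}
Then $\cF$ is symmetric under $\alpha\leftrightarrow\ab$, and at fixed $v$,
\begin{align}
d\cF=m_\ab\,dh_\alpha+m_\alpha\,dh_\ab,
\qquad
d\cG=m_\ab\,dh_\alpha-h_\ab\,dm_\alpha.
\label{dFG}
\end{align}
\end{lemma}

\begin{proof}
\cond1 Let $0<\alpha<\ell$. Put $k(x)=\epsilon(K(x-q)+K(x+q))$, so that $\langle\xi,k\rangle=2\xi(q)-2$. Differentiating (\ref{dress}) in $q$ and in $x$ gives
\begin{align*}
(1-\epsilon K_I)\,\partial_q\re\rho_\alpha=\re\rho_\alpha(q)\,k,
\qquad
\partial_\alpha\phi'_\alpha=e''_\alpha=(1-\epsilon K_I)E''_\alpha+E'_\alpha(q)\,k.
\end{align*}
Pairing with $\xi$, we find $\partial_qS_\alpha=2\xi(q)\re\rho_\alpha(q)$ and $\partial_\alpha S_\alpha=2\xi(q)\im\rho_\alpha(q)$. Since $E_\alpha(\pm q)=0$, at fixed $x$ we have
\begin{align}
dE_\alpha=-\xi\,dh_\alpha-2\pi\re\rho_\alpha\,d\alpha.
\label{dE}
\end{align}
Differentiating $E_\alpha(q)=0$ now gives $\xi(q)\,dh_\alpha=2\pi\big(\im\rho_\alpha(q)\,dq-\re\rho_\alpha(q)\,d\alpha\big)$. Together these prove (\ref{CR}) with $\zeta=2\pi i\rho_\alpha(q)/\xi(q)$. The signs for $\alpha>0$ follow from lemma \ref{l-pos}.

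Away from $x=0$, $\Pi_\alpha(x)$ is analytic and odd in $\alpha\in\RR$, and antiperiodic if $\ell<\infty$. Its $\alpha$-derivative at $\alpha=0$ is positive. So lemma \ref{l-pos}.{\bf 2} extends $m$, with $\partial_\alpha m>0$ at $\alpha=0$. The form $\kappa(\partial_qm\,d\alpha-\partial_\alpha m\,dq)$ equals $dh$ for $0<\alpha<\ell$, so it is closed everywhere and extends $h$. The extension is even because $\partial_qm$ is odd. It is antiperiodic because $e_{\ell-\alpha}=-e_\alpha$.

\cond2 For positive arguments, (\ref{dE}) and an integration by parts give
\begin{align}
dW(\alpha,\beta)=-S_\beta\,dh_\alpha-\langle\re\rho_\alpha,\phi'_\beta\rangle\,d\alpha-\langle\im\rho_\alpha,e'_\beta\rangle\,d\beta.
\label{dW}
\end{align}
Both brackets are symmetric in $\alpha,\beta$. In $d\cF$ each of them is therefore multiplied by $\pm(d\alpha+d\ab)=0$, and the remaining terms give (\ref{dFG}).
\end{proof}

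\subsection{The change of variables $(q,\alpha)\mapsto(s,H)$}

\begin{lemma}
\label{l-chart}
The map $(q,\alpha)\mapsto(s,H)=(\hf-m_\alpha,h_\alpha)$ is a diffeomorphism of $(0,q_*)\times(0,\ell/2)$ onto $(0,\hf)\times(H_0,\infty)$. On this set $H<\log r(\alpha)$. The inverse function $\alpha$ decreases strictly in both $s$ and $H$, and $q$ decreases strictly in $H$.
\end{lemma}

\begin{proof}
By (\ref{CR}) we have $dq-i\,d\alpha=-(dH-i\kappa\,ds)/\zeta$, with $\zeta$ in the open first quadrant. So the map is a local diffeomorphism with the stated monotonicity. Also $m$ decreases in $q$ and increases in $\alpha$, while $h$ decreases in both. As $q\to0$ we have $h_\alpha\to\log r(\alpha)$. As $\alpha\to\ell/2$, $e_\alpha$ tends uniformly on $I$ to $H_0$, and so $h_\alpha\to H_0$. Hence $H_0<H<\log r(\alpha)$, and $0<s<\hf$ by lemma \ref{l-pos}.

It remains to show that the map is proper, since it is then a covering of a simply connected set. Let $(q,\alpha)$ tend to a boundary point $(q_1,\alpha_1)$, possibly at infinity.

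If $q_1=\alpha_1=0$, then $h_\alpha=(e_\alpha(q)+o(1))/\xi(q)\to\infty$. If $q_1=0<\alpha_1$, then $\phi'_\alpha$ is bounded and $s\to0$. If $\alpha_1=0<q_1$, then $m_\alpha\to0$ by monotonicity in $q$ and $m(q,0)=0$. If $\alpha_1=\ell/2$, then $H\to H_0$. In the remaining case $q_1=q_*$, and lemma \ref{l-pos} with monotonicity in $\alpha$ gives $s\to\hf$ or $H\to H_0$.
\end{proof}

Replacing $\alpha$ by $-\alpha$ gives the same parametrization of $(\hf,1)\times(H_0,\infty)$.

\section{Free energy $F(\eta,H)$ of the auxiliary lattice}
\label{s-aux}

\subsection{Definition of $F(\eta,H)$}

Fix weights (\ref{target}), and fix $q_0\in(0,q_*)$ and $\alpha\neq0$ with $-\ell/2<\alpha<v$. Thus $0<\ab<\ell$. Choose $\beta\in(|\alpha|,\ell/2)$.

Start from a lattice in which direct and reflected columns with parameter $\beta$ alternate. Replace a rational fraction $\eta\geq0$ of these pairs, periodically, by pairs of direct columns with parameter $\ab$. Give every row the rapidity $u=\alpha$. All weights are then positive, and the inserted columns have exactly the weights (\ref{target}).

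Let $F(\eta,H)$ be the free energy (\ref{exchange}) of this lattice, with a small horizontal field $H$ and the fixed vertical field $V=-h(q_0,\alpha)$. We put $\delta=\eta+|H|$ and $S_*=\lim_{q\to q_*}S_\beta$. The function $q\mapsto S_\beta$ increases from $0$ to $S_*$, and $S_*=\hf$ if $\Delta\leq1$.

\subsection{Conditions on the Bethe roots}

Let $p=\eta(\phi_\ab+ie_\ab-\phi_\beta)-iH$. We continue $p$, $\phi_\beta$ and $\theta$ analytically near the real line. With $\lambda_j=ix_j$, the Bethe equations (\ref{bethe}) follow from
\begin{align}
\Phi_j(x):=\phi_\beta(x_j)+p(x_j)+\frac\epsilon L\sum_{l=1}^{n}\theta(x_j-x_l)-\frac{2\pi}L\Big(j-\frac{n+1}2\Big)=0,
\qquad1\leq j\leq n.
\label{logbethe}
\end{align}

\begin{lemma}
\label{l-roots}
Let $J\subset(0,S_*)$ be a compact interval. Suppose that $\delta$ and $1/L$ are small enough and $n/L\in J$, and define $q$ by $S_\beta=n/L$. Then (\ref{logbethe}) has a solution with the following properties, uniformly in $n$.
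\cond1 Each $x_j$ is within $O(\delta+1/L)$ of $I$. The set $\{\lambda_j\}$ is closed under complex conjugation. It has no real element if $n$ is even, and one if $n$ is odd.
\cond2 For any fixed function $\psi$ analytic near the real line,
\begin{align}
\frac1L\sum_j\psi(x_j)=\langle\psi,\re\rho_\beta\rangle-\frac1{2\pi}\langle(\psi')^\dr,p\rangle+O(\delta^2+1/L).
\label{sum}
\end{align}
\cond3 The eigenvalue (\ref{eig}) at $u=\alpha$ is $\Lambda_{L,n}$.
\end{lemma}

\begin{proof}
\cond1 The function
\begin{align*}
z(x)=\phi_\beta(x)+\epsilon\int_I\theta(x-y)\re\rho_\beta(y)\,dy
\end{align*}
is odd, with $z'=2\pi\re\rho_\beta>0$ on $I$ and $z(q)=\pi n/L$. Define $y_j\in I$ by $z(y_j)=\frac{2\pi}L(j-\frac{n+1}2)$. For smooth $\psi$ we have $L^{-1}\sum_j\psi(y_j)=\langle\psi,\re\rho_\beta\rangle+O(1/L)$. In particular $\Phi_j(y)=p(y_j)+O(1/L)$. Consider the matrix
\begin{align*}
N_{jl}=\delta_{jl}\,z'(y_j)-\frac\epsilon L\theta'(y_j-y_l).
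\end{align*}
We have $N\,{\rm diag}(z'(y_l))^{-1}=1-\epsilon\mathsf K$, where $\mathsf K$ is non-negative with row sums $(K_I1)(y_j)+O(1/L)$. These are bounded away from $1$, so $N^{-1}$ is bounded in the operator norm of $\ell^\infty$, uniformly in $L$.

In that norm the Jacobian matrix of $\Phi$ is $N+O(\delta+1/L+\|x-y\|_\infty)$. Hence $x\mapsto x-N^{-1}\Phi(x)$ is a contraction of a complex $\ell^\infty$ ball about $y$ of fixed small radius. Its fixed point solves (\ref{logbethe}), has invertible Jacobian, and satisfies
\begin{align}
x-y=-N^{-1}p(y)+O(\delta^2+1/L).
\label{shift}
\end{align}
The $x_j$ are distinct, because by (\ref{logbethe}) one and the same function takes distinct values at them. Uniqueness of the fixed point gives $x_{n+1-j}=-\overline{x_j}$, which proves {\bf 1}.

\cond2 The Riemann sum estimate and (\ref{dress}) give $(N^{-1}p(y))_j=p^\dr(y_j)/z'(y_j)+O(1/L)$. Insert (\ref{shift}) into the Taylor expansion of $\psi$.

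\cond3 We join our lattice to a homogeneous one at $\Delta=0$, keeping $\epsilon$, $L$, $n$ and the pattern of columns fixed. Start at $\omega=\pi/2$ and $H=0$, with all column parameters equal to $\hf$. First decrease the parameter of the background columns to a small value $\beta_0$. Next move $\omega^2$ along the real line to its final value. Last, move $\beta_0$ to $\beta$, the parameter of the inserted columns to $\ab$, and the field to $H$.

For small $\beta_0$, every density in $J$ is attained all along this path, by a value of $q<q_*$ which varies continuously. In the first and last stages this holds because $S_\beta$ decreases in $\beta$. For the second stage fix $q_1$ smaller than $q_*$ throughout. As $\beta_0\downarrow0$, $m(q_1,\beta_0)$ decreases to zero, uniformly in $\omega$ by Dini's theorem.

The path and $J$ are compact, so the contraction above is uniform along the path, and gives a continuous family of solutions. The $x_j$ are distinct and close to $I$, and $2q<2q_*$, so the hypotheses of lemma \ref{l-aba} hold. The Jacobian is invertible, so by lemma \ref{l-aba}.{\bf 3} the vector $|\Psi\rangle$ never vanishes.

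At the start of the path all columns are identical, $\theta=0$, and $r(\hf+\lambda_j)=e^{-2\pi i(j-(n+1)/2)/L}$. At $\Delta=0$ the Bethe wavefunction is the Slater determinant of these plane waves \cite{kbi}. Its component with paths at $k_1<\cdots<k_n$ is thus a constant times $\prod_{j<l}\sin(\pi(k_l-k_j)/L)>0$. So $|\Psi\rangle$ starts as the Perron-Frobenius vector of $T(0)$.

The matrix $T(0)$ is primitive along the whole path, and its dominant eigenvalue is simple. The set of points where $|\Psi\rangle$ is the dominant eigenvector is therefore both open and closed. At the end of the path $|\Psi\rangle$ is proportional to a positive vector, so it is also the Perron-Frobenius vector of $T(\alpha)$.
\end{proof}

\subsection{Evaluation of $F(\eta,H)$ by rows}

We shall twice use the following elementary fact. If $Y_0,Y_1$ are continuous on a compact set and $Y_0$ has a unique maximizer $y_0$, then
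\begin{align}
\max(Y_0+\delta Y_1)=Y_0(y_0)+\delta Y_1(y_0)+o(\delta).
\label{envelope}
\end{align}
The same holds with several small parameters.

\begin{lemma}
\label{l-rows}
As $\delta\to0$,
\begin{align}
F(\eta,H)=(1-\eta)F(0,0)+\eta\,\cG(q_0,\alpha)+H\,m(q_0,\alpha)+o(\delta).
\label{rows}
\end{align}
\end{lemma}

\begin{proof}
Take $n/L=s\in J$, with $q$ as in lemma \ref{l-roots}, and put $\tau=\sgn\alpha$. Write (\ref{eig}) at $u=\alpha$ as $\Lambda_1+\Lambda_2$, where $\Lambda_1$ is the term containing $\prod_jr(|\alpha|-\tau\lambda_j)$. The other term contains $\prod_jr(-|\alpha|+\tau\lambda_j)$.

Apply (\ref{sum}) to $\psi(x)=\log r(|\alpha|-i\tau x)=e_\alpha+i\tau\phi_\alpha$, for which $(\psi')^\dr=E'_\alpha+2\pi i\tau\re\rho_\alpha$. The two terms on its right hand side are $W(\alpha,\beta)+h_\alpha s$ and
\begin{align*}
\eta\big(W(\alpha,\ab)-W(\alpha,\beta)\big)+\tau\eta\big(W(\ab,\alpha)+h_\ab S_\alpha\big)-\tau HS_\alpha.
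\end{align*}
The prefactor of $\Lambda_1$ contributes $(1-\eta)w_0+\eta\log w+\tau H/2$, where $2w_0=\log\big(a(\beta-|\alpha|)\,b(\beta+|\alpha|)\big)$. Setting $Y=w_0+W(\alpha,\beta)+\hf h_\alpha$ and comparing with (\ref{FG}), we obtain
\begin{align}
L^{-1}\log\Lambda_1=(1-\eta)Y+\eta\,\cG+h_\alpha(s-\hf)+Hm_\alpha+O(\delta^2+1/L).
\label{L1}
\end{align}

We claim that $g_L(s,H)$ has the same expansion. Let $\epsilon=1$. For real $x$,
\begin{align*}
|a(|\alpha|+ix)|^2-|a(-|\alpha|+ix)|^2=[2]\,[2|\alpha|]\geq0.
\end{align*}
It follows that
\begin{align*}
L^{-1}\log|\Lambda_2/\Lambda_1|\leq\hf\log\frac{r(\beta+|\alpha|)}{r(\beta-|\alpha|)}+O(\delta+1/L)<0,
\end{align*}
which proves the claim in this case.

Let $\epsilon=-1$. By lemma \ref{l-roots}.{\bf 1} we have $\Lambda_1>0$, while $\Lambda_2$ has the sign $(-1)^n$, because $r(-|\alpha|)<0$. For odd $n$, positivity of $\Lambda_{L,n}$ forces $|\Lambda_2|<\Lambda_1$. By (\ref{sum}), $L^{-1}\log|\Lambda_2/\Lambda_1|$ is a uniformly Lipschitz function of $s$ up to $O(\delta^2+1/L)$. So it is at most $O(\delta^2+1/L)$ for even $n$ as well. For even $n$ both terms are positive and the claim follows, and (\ref{lip}) extends it to odd $n$.

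Now let $g_0(s)$ be a limit of $g_L$ at $\delta=0$, along a subsequence of the sizes $L=k!$. It is continuous on $[0,1]$ and symmetric about $\hf$. On $(0,S_*)$ we have $g_0=Y+h_\alpha(s-\hf)$, and (\ref{dW}) gives $dg_0/ds=h(q,\alpha)$. This decreases strictly with $s$. Hence on $[0,S_*]$ the function $g_0(s)+V(s-\hf)$ has a unique maximizer $s_0$, corresponding to $q=q_0$, and its maximum is $Y(q_0)$.

We check that $s_0$ is also the unique maximizer on $[0,1]$. If $\Delta\leq1$ this follows from $S_*=\hf$, $V<0$ and the symmetry of $g_0$. If $\Delta>1$, apply (\ref{exchange}) to the lattice with $\delta=0$ and vertical field $-H_0$. By lemma \ref{l-sym} the direct and reflected columns contribute opposite linear functions of $t$, so for all $s$,
\begin{align*}
g_0(s)-H_0(s-\hf)\leq\hf\log\big(a(\beta+\alpha)\,a(\beta-\alpha)\big).
\end{align*}
By lemma \ref{l-pos}.{\bf 4}, the left hand side at $s=S_*$ is $\lim_{q\to q_*}Y\geq w_0+\hf\log r(\beta+|\alpha|)$, which is the right hand side. So $S_*$ maximizes $g_0(s)-H_0(s-\hf)$. Since $V<-H_0$, no $s>S_*$ can maximize $g_0(s)+V(s-\hf)$.

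Choose $J$ with $s_0$ in its interior. By lemma \ref{l-limit}.{\bf 1}, $g_L$ differs from its value at $\delta=0$ by $O(\delta)$, uniformly in $s$. For small $\delta$ and large $L$ in our subsequence, the first maximum in (\ref{exchange}) is therefore attained in $J$. There we may use (\ref{L1}), and (\ref{envelope}) gives (\ref{rows}).
\end{proof}

\subsection{Evaluation of $F(\eta,H)$ by columns}

\begin{lemma}
\label{l-cols}
For the weights (\ref{target}), $0<q<q_*$, $-\ell/2<\alpha<v$ and $\alpha\neq0$, we have
\begin{align}
G(\hf-m_\alpha,h_\alpha)=\cG(q,\alpha).
\label{GG}
\end{align}
\end{lemma}

\begin{proof}
Take $q_0=q$. Let $G_0(t)$ be the mean of the functions $G_{a_k,b_k,c}(t,V)$ for the two background columns. The second expression in (\ref{exchange}) reads
\begin{align*}
F(\eta,H)=\max_t\Big((1-\eta)G_0(t)+\eta\,G(t,V)+H(t-\hf)\Big).
\end{align*}
If $t$ maximizes $G_0$, then $F(0,H)\geq F(0,0)+H(t-\hf)$ for both signs of $H$. By (\ref{rows}) this forces $t=\hf+m_\alpha$, so the maximizer is unique. Now (\ref{envelope}) gives
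\begin{align*}
F(\eta,0)=(1-\eta)F(0,0)+\eta\,G(\hf+m_\alpha,-h_\alpha)+o(\eta).
\end{align*}
Compare with (\ref{rows}) and use $G(1-s,-H)=G(s,H)$.
\end{proof}

\section{Free energy $f(H,V)$ and surface tension $\sigma(s,t)$}
\label{s-free}

\subsection{Hessian of $\cG$}

By (\ref{CR}), $s=\hf-m_\alpha$ and $H=h_\alpha$ are local coordinates at every point $(q,\alpha)$. In these coordinates (\ref{dFG}) reads
\begin{align}
d\cG=h_\ab\,ds+m_\ab\,dH.
\label{dG}
\end{align}

\begin{lemma}
\label{l-hess}
At all points of $(0,q_*)\times\RR$ we have
\begin{align}
\partial_Hm_\ab>0,\qquad\partial_sh_\ab=-\kappa^2\,\partial_Hm_\ab<0.
\label{hess}
\end{align}
\end{lemma}

\begin{proof}
Write (\ref{CR}) at $\ab$, conjugate it, and compare with (\ref{CR}) at $\alpha$. This gives
\begin{align*}
dh_\ab-i\kappa\,dm_\ab=\chi\,(dH-i\kappa\,ds),\qquad\chi=\zeta(q,\alpha-v)/\zeta(q,\alpha).
\end{align*}
Thus $\partial_Hm_\ab=-\im\chi/\kappa$ and $\partial_sh_\ab=\kappa\im\chi$, and it remains to show that $\im\chi<0$.

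Let $\vartheta(\alpha)$ be the continuous argument of $\zeta(q,\alpha)$ with $\vartheta(0)=0$. It is odd, analytic and independent of $v$, and it lies in $(0,\pi/2)$ for $0<\alpha<\ell/2$. If $\ell<\infty$, then $\vartheta(\alpha+\ell)=\vartheta(\alpha)+\pi$.

Whenever $-\ell/2<\alpha-v<\alpha<0$, lemma \ref{l-cols} identifies $\cG$ with $G$, which is convex in $H$. Hence $\im\chi\leq0$, that is, $\vartheta(\alpha-v)\leq\vartheta(\alpha)$. Since $v$ is arbitrary, $\vartheta$ is non-decreasing on $(-\ell/2,0)$, and so on $\RR$. Being analytic and non-constant, it is strictly increasing. Therefore $0<\vartheta(\alpha)-\vartheta(\alpha-v)<\pi$ for all $\alpha$.
\end{proof}

For $H>H_0$, the derivative $\partial_s\cG=h_\ab$ is thus strictly decreasing in $s$ on $(0,\hf)$ and on $(\hf,1)$. Its values at $s<\hf$ and at $1-s$ are $h(q,v-\alpha)$ and $h(q,v+\alpha)$, with the same $q$ and $\alpha>0$. The first is larger, since $h$ is even and decreasing on $[0,\ell)$. Letting $s\to\hf$, we conclude that
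\begin{align}
\partial_s\cG\ \text{is strictly decreasing in $s$ on}\ (0,\hf)\cup(\hf,1).
\label{concave}
\end{align}

\subsection{Evaluation of $G(s,H)$ and $f(H,V)$}

\begin{theorem}
\label{main}
Let the weights be (\ref{target}), with any real $\Delta$. As $L\to\infty$ and $n/L\to s$, the quantity $L^{-1}\log\Lambda_{L,n}$ converges to a continuous function $G(s,H)=G(1-s,-H)$, and
\begin{align}
f(H,V)=\max_{0\leq s\leq1}\Big(G(s,H)+V(s-\hf)\Big).
\end{align}
If $\Delta\geq1$ and $|H|\leq H_0$, then $G(s,H)=\log a+H(s-\hf)$. For any $\Delta$, every point with $H>H_0$ and $s\neq0,\hf,1$ is uniquely of the form $(s,H)=(\hf-m(q,\alpha),h(q,\alpha))$ with $0<q<q_*$ and $0<|\alpha|<\ell/2$. At such a point,
\begin{align}
G(s,H)=
\begin{cases}
\displaystyle\log b+\frac H2+\int_{-q}^{q}\rho_\alpha(x)\log r(v-\alpha-ix)\,dx,&0<\alpha<v,\\[10pt]
\displaystyle\log a-\frac H2+\int_{-q}^{q}\rho_\alpha(x)\log r(\alpha-v+ix)\,dx,&\alpha>v,\\[10pt]
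\displaystyle\log a+\frac H2-\int_{-q}^{q}\rho_{|\alpha|}(x)\log r(v-\alpha+ix)\,dx,&\alpha<0.
\end{cases}
\label{syy}
\end{align}
Together with continuity and the symmetry of $G$, these formulae determine $G$ and $f$ everywhere.
\end{theorem}

The first two lines of (\ref{syy}) are the two terms of (\ref{eig}), with the roots replaced by a complex density on the straight segment from $\alpha-iq$ to $\alpha+iq$. The condition $E_\alpha(q)=0$ which fixes $H$ says that the counting function is real at its ends. This is the prescription of \cite{syy,nol,nk}. After reversal of all arrows, the third line gives the corresponding formula for $s<\hf$ and negative field.

\begin{proof}
By (\ref{pair}), the right hand side of (\ref{syy}) is $\cG$. If we prove $G=\cG$ for our subsequential limit, then all such limits agree and the full sequence converges. The other statements are contained in lemmas \ref{l-sym} and \ref{l-chart}. By lemma \ref{l-cols}, only the case $v<\alpha<\ell/2$ remains. We deduce it from the symmetry $f(H,V)=f(-V,-H)$.

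Fix $H>H_0$. By lemma \ref{l-chart}, the values of $s$ with $\alpha>v$ form a possibly empty interval $(0,s_1)$, with $s_1\leq\hf$. On $[s_1,1]$ the function $G(\cdot,H)$ is continuous and agrees with $\cG$ except possibly at the ends and at $\hf$, where $\cG$ may be undefined. So it is strictly concave there, by (\ref{concave}).

Let $0<s<s_1$. As the field increases at fixed $s$, the parameter $\alpha$ decreases to $0$, because $h_\alpha<\log r(\alpha)$. So $\alpha=v$ at some field $H_1>H$. Beyond $H_1$ lemma \ref{l-cols} applies, and by (\ref{dG}) the right derivative of $G(s,\cdot)$ at $H_1$ is $m(q,0)=0$. By convexity, $G(s,\cdot)$ is non-increasing on $(-\infty,H]$. By continuity the same holds for $s=0$, if $s_1>0$.

Suppose that $H+V>0$ and that some $s\in[0,s_1)$ maximizes $G(s,H)+V(s-\hf)$. Let $y\leq0$ be the left derivative of $G(s,\cdot)$ at $H$. Then $(y,s-\hf)$ is a subgradient of $f$ at $(H,V)$, so
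\begin{align*}
0=f(-V,-H)-f(H,V)\geq-(H+V)(y+s-\hf)>0.
\end{align*}
This is impossible. For $H+V>0$ the maximum is therefore attained in $[s_1,1]$, and any critical point there is the maximizer.

Now let $v<\alpha<\ell/2$. Then $\ab<0$ and $|\ab|<\alpha$, so $h_\ab>h_\alpha$. Apply the last paragraph to the fields $(h_\ab,-h_\alpha)$. By (\ref{dG}), the point with parameters $(q,\ab)$ is critical, and it has $s>\hf$. Hence
\begin{align*}
f(h_\alpha,-h_\ab)=f(h_\ab,-h_\alpha)=\cF(q,\ab)=\cF(q,\alpha).
\end{align*}
By (\ref{hess}), the map $(q,\alpha)\mapsto(H,V)=(h_\alpha,-h_\ab)$ is a local diffeomorphism. So $f$ is differentiable at these points, with $\partial_Vf=-m_\alpha$ by (\ref{dFG}). The maximizer defining $f(H,V)$ must then be $s=\hf-m_\alpha$, and $G(s,H)=\cF-m_\alpha h_\ab=\cG$.
\end{proof}

\subsection{Evaluation of $\sigma(s,t)$}

For $\Delta<1$ let $\mathcal U$ be the open unit square with its centre removed. For $\Delta\geq1$ let
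\begin{align}
\mathcal U=\Big\{(s,t)\in(0,1)^2:\ |\artanh(2t-1)-\artanh(2s-1)|>H_0v\Big\}.
\end{align}

\begin{theorem}
\label{tension}
Let the weights be (\ref{target}).
\cond1 Up to the symmetry $(s,t)\mapsto(1-s,1-t)$, every point of $\mathcal U$ has the form $(\hf-m_\alpha,\hf+m_\ab)$. On $\mathcal U$ the surface tension is real analytic, its gradient is given by (\ref{param}), and its Hessian is positive definite, with
\begin{align}
\det{\rm Hess}\,\sigma=\pi^2/\xi(q)^4.
\label{det}
\end{align}
In particular, for $\Delta<1$ it is strictly convex on $(0,1)^2$.
\cond2 If $\Delta\geq1$, then $\sigma(s,t)=H_0|t-s|-\log a$ on $(0,1)^2\setminus\mathcal U$.
\end{theorem}

\begin{proof}
By theorem \ref{main} and (\ref{concave}), $G$ is concave in $s$. Hence
\begin{align}
\sigma(s,t)=\sup_H\big(H(t-\hf)-G(s,H)\big).
\label{partial}
\end{align}

\cond1 If $\ell<\infty$, the shift $\alpha\mapsto\alpha+\ell$ acts as $(s,H)\mapsto(1-s,-H)$ and preserves the right hand side of (\ref{dG}). So for every $\Delta$, the continuous function $G(\hf-m_\alpha,h_\alpha)$ on $(0,q_*)\times\RR$ has the differential (\ref{dG}) outside a discrete set of lines. It is therefore analytic, and (\ref{dG}) holds everywhere.

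At $t=\hf+m_\ab$ the supremum (\ref{partial}) is attained at $H=h_\alpha$, and $\partial_H^2G>0$ there. Thus $\sigma$ is analytic near $(s,t)$ and satisfies (\ref{param}). Its Hessian has $\partial_t^2\sigma=1/\partial_H^2G>0$ and determinant $-\partial_s^2G/\partial_H^2G=\kappa^2$. It remains to find the points which are covered.

For $s=\hf$ take $\alpha=0$. Then $t-\hf=m(q,v)$ decreases from $\hf$ to the limit given in lemma \ref{l-pos}, which covers the points of $\mathcal U$ with $s=\hf<t$.

Let $s\neq\hf$. Since $G(s,H)-|H|/2$ is bounded, $\hf+\partial_HG$ tends to $1$ as $H\to\infty$ and to $0$ as $H\to-\infty$. If $\Delta<1$ every real $H$ is attained, the value $H=0$ by $\alpha=\pm\ell/2$. So every $t\in(0,1)$ is covered. Strict convexity follows, since $\sigma$ is convex and has positive definite Hessian except at one point.

If $\Delta\geq1$, the fields $H>H_0$ cover an interval $t_+(s)<t<1$. As $H\downarrow H_0$, both $q$ and $|\alpha|$ increase, and one of them reaches the end of its range. For $\Delta>1$ the bound $2|m_\alpha|\geq\tanh(H_0|\alpha|)$ keeps $\alpha$ bounded, so $q\to q_*$. The convergence of $m$ in lemma \ref{l-pos}.{\bf 4} is locally uniform in $\alpha\in\RR$, by Dini's theorem. In the limit $1-2s=\tanh(H_0\alpha)$ and $2t_+-1=\tanh(H_0\ab)$, which is the boundary of $\mathcal U$. For $\Delta=1$, lemma \ref{l-pos}.{\bf 3} forces $|\alpha|\to\infty$. Then $P_{\alpha-v}/P_\alpha\to1$ uniformly, so lemma \ref{l-pos}.{\bf 2} gives $m_\ab/m_\alpha\to-1$ and $t_+(s)=s$.

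\cond2 Let $s\neq\hf$ and $s\leq t\leq t_+(s)$. By lemma \ref{l-sym} and the last paragraph, $t-\hf$ is a subgradient of $G(s,\cdot)$ at $H_0$. So (\ref{partial}) equals $H_0(t-s)-\log a$. The other points follow by continuity and symmetry.
\end{proof}

Since $q$ is determined by $\Delta$, $s$ and $H$, the determinant (\ref{det}) does not depend on $v$ when it is written in the variables $s,H$. This is the relation, found from the Bethe Ansatz in \cite{nk}, on which the commuting flows of limit shapes in \cite{rs} are based. At $\Delta=0$ we have $\xi=1$, and (\ref{det}) becomes the Monge-Amp\`ere equation $\det{\rm Hess}\,\sigma=\pi^2$ of the dimer model.

\end{document}
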